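\documentclass[10pt]{article}

\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rmq}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\Cone}{\mathcal C}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\at}{\mathrm{at}}

\title{Dimension and smoothness are isomorphic invariants\\ of the Sobolev spaces $W^{k,1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the Banach spaces $W^{k,1}$ and $BV^k$ on an open subset of $\R^n$.
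By extracting a finite-dimensional symbol from an arbitrary bounded operator between two such spaces, we prove that their isomorphism type determines $n$, and that it also determines $k$ when $n\geq 2$.
No regularity of the open set is needed, and the scalars may be real or complex.
\end{abstract}

\tableofcontents

\pagebreak

\section{Introduction and statement of the results}

\begin{minipage}{0.85\linewidth}
Operators are linear and bounded. An operator \emph{factors through} a Banach space $Y$ if it can be written $BA$, where $A$ takes its values in $Y$ and $B$ is defined on $Y$.
We set $\N=\{1,2,\dots\}$ and $\T=\R/2\pi\Z$. Tori carry their normalized Haar measure, and $e_\xi(x)=e^{i\xi\cdot x}$.
If $\rho$ is a scalar or vector measure, $\|\rho\|$ is its total variation, $\rho^{\at}$ is its atomic part, $\rho^c=\rho-\rho^{\at}$ and $\langle\rho,g\rangle=\int g\,d\rho$.
\end{minipage}

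\subsection{Introduction}

Let $k,n\in\N$. When $1<p<\infty$, the operator $(1-\Delta)^{k/2}$ maps the Sobolev space $W^{k,p}(\R^n)$ isomorphically onto $L^p(\R^n)$. As a Banach space, $W^{k,p}(\R^n)$ therefore remembers neither $k$ nor $n$. On the line the same happens for $p=1$, since $(1+\frac{d}{dx})^k$ is an isomorphism from $W^{k,1}(\R)$ onto $L^1(\R)$.

The case $p=1$, $n\geq2$ is different. Ornstein \cite{Orn} showed that there are no $L^1$ estimates between homogeneous differential operators of the same order with constant coefficients, except those that come from linear dependence. After the work of Henkin \cite{Hen} on spaces of continuously differentiable functions, Kislyakov \cite{Kis} proved that $W^{k,1}$ in two or more variables is not isomorphic to an $L^1$ space. Pe{\l}czy\'nski and Wojciechowski \cite{PW02} went further: neither this space nor the space $BV^k$, in which the derivatives of order $k$ are allowed to be measures, is isomorphic to a complemented subspace of a Banach lattice. An account of the isomorphic theory is given in \cite{PW03}.

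\smallskip

These theorems separate $n=1$ from $n\geq2$. They come from the Sobolev embedding in the plane, and so they treat all $n\geq2$ and all $k$ alike. They leave the classification problem:
\begin{center}
\emph{are the spaces $W^{k,1}(\R^n)$, $k\geq1$, $n\geq2$, pairwise non-isomorphic?}
\end{center}
For Hardy spaces $H^1$ of polydiscs and for polydisc algebras, the corresponding question on the number of variables was answered by Bourgain \cite{BouH1,BouA}. For Sobolev spaces it has, to our knowledge, remained open.

\smallskip

We answer it in the affirmative, for $W^{k,1}$ as well as for $BV^k$, and on arbitrary open sets. The reason is easiest to see when $k=1$. We show that an operator $A$ from $W^{1,1}(\T^m)$ to $W^{1,1}(\T^n)$ acts on most waves of high frequency like a sum of weighted composition operators. The weight that carries a wave of direction $v$ from the point $x$ to the point $y$ is a vector $\alpha_v(x,y)\in\R^n$. If $A$ has a left inverse, then at some pair $(x,y)$ every martingale with increments along the vectors $\alpha_v(x,y)$ dominates, in $L^1$, the corresponding martingale with increments along the vectors $v$. By Ornstein's phenomenon, $v$ is then a linear function of $\alpha_v(x,y)$, which forces $m\leq n$.

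\smallskip

Several ingredients are due to other authors. The use of the atoms of a kernel to analyse an operator on $L^1$ is Kalton's \cite{Kal}. It cannot be applied directly here, because an operator defined on gradients need not extend to all integrable vector fields; Proposition \ref{symbol} is our substitute. Ornstein's theorem was applied to Fourier multipliers of $W^{k,1}$ by Bonami and Poornima \cite{BP}. Martingales with constrained increments go back to Janson \cite{Jan} and serve as a model for Sobolev spaces in \cite{ASW}. We transfer them to the torus with rapidly increasing frequencies, as Bourgain does in \cite{BouUMD}. Finally, Lemma \ref{ornstein} is a martingale version of Ornstein's theorem, and its proof follows the convexity arguments of Kirchheim and Kristensen \cite{KK} and of Kazaniecki, Stolyarov and Wojciechowski \cite{KSW}.

\subsection{Symmetric tensors}

Let $\Sym^k(\R^m)$ be the Euclidean space of real symmetric tensors of order $k$ over $\R^m$. Its dimension is $\binom{m+k-1}{k}$, and it contains the closed cone
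$$\Cone^k(\R^m)=\{t\,\zeta^{\otimes k}:\ t\in\R,\ \zeta\in\R^m\}.$$
A polynomial that vanishes on $\Z^m$ is zero. Hence the tensors $v^{\otimes k}$, $v\in\Z^m$, span $\Sym^k(\R^m)$.

The derivative $D^kf$ of a function of $m$ variables takes its values in $\Sym^k(\R^m)$, or in its complexification if $f$ is complex. For instance, $D^ke_\xi=i^k\xi^{\otimes k}e_\xi$.

\subsection{Definition of the spaces}

By a \emph{domain of dimension $m$} we mean either a nonempty open subset of $\R^m$ or the torus $\T^m$.

\begin{defi}
Let $U$ be a domain and $k\in\N$. The space $BV^k(U)$ consists of the functions $f$ such that $D^bf$ is integrable on $U$ for $0\leq b<k$ and $D^kf$ is a finite measure. It is normed by
$$\|f\|=\sum_{b=0}^{k-1}\|D^bf\|_{L^1(U)}+\|D^kf\|.$$
The Sobolev space $W^{k,1}(U)$ is the closed subspace on which $D^kf$ is absolutely continuous.
\end{defi}

\subsection{Statement of the results}

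In the following statements, $U$ is a domain of dimension $m$, $V$ is a domain of dimension $n$, and $k,l\in\N$. The scalars are real or complex.

\begin{theo}\label{main1}
Suppose that $W^{k,1}(U)$ is isomorphic to $W^{l,1}(V)$, or that $BV^k(U)$ is isomorphic to $BV^l(V)$. Then $m=n$. If this common dimension is at least $2$, then also $k=l$.
\end{theo}

\begin{rmq}
Together with the one-dimensional case recalled above, this is a complete classification on Euclidean spaces: $W^{k,1}(\R^m)$ and $W^{l,1}(\R^n)$ are isomorphic if and only if $m=n=1$ or $(k,m)=(l,n)$.
\end{rmq}

Theorem \ref{main1} comes from a one-sided statement, which turns a factorization between Banach spaces into a relation between finite-dimensional cones.

\begin{theo}\label{main2}
Suppose that the inclusion of $W^{k,1}(U)$ in $BV^k(U)$ factors through $W^{l,1}(V)$ or through $BV^l(V)$. Then there is a linear map $\Lambda:\Sym^l(\R^n)\to\Sym^k(\R^m)$ such that
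$$v^{\otimes k}\in\Lambda\big(\Cone^l(\R^n)\big)\qquad\text{for all }v\in\Z^m.$$
\end{theo}

\begin{cor}\label{numerical}
Under the assumption of Theorem \ref{main2},
$$m\leq n\qquad\text{and}\qquad\binom{m+k-1}{k}\leq\binom{n+l-1}{l}.$$
\end{cor}

For a fixed order of smoothness, this describes all complemented embeddings.

\begin{cor}[Complemented subspaces]\label{complemented}
The space $W^{k,1}(\R^m)$ is isomorphic to a complemented subspace of $W^{k,1}(\R^n)$ if and only if $m\leq n$. The same holds for $BV^k$.
\end{cor}

\begin{rmq}
The word ``complemented'' cannot be dropped, since every $W^{k,1}(\R^m)$ embeds in $L^1(\R)$. When $k\neq l$, we do not claim that the conditions of Corollary \ref{numerical} are sufficient for a factorization.
\end{rmq}

\section{Kernels, martingales and waves}

In Sections 2 to 4 the function spaces are complex. The letter $E$ denotes the complexification of a finite-dimensional Euclidean space, $(\Omega,\mu)$ is a $\sigma$-finite measure space, and $K_J$ is the Fej\'er kernel of order $J$ on the torus under consideration.

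\subsection{Preliminaries}

We need Wiener's lemma with bounds that are invariant under shifts of the frequency. Put $Q_N=\{1,\dots,N\}^d$.

\begin{lem}\label{wiener}
Let $\rho$ be an $E$-valued measure on $\T^d$, and let $P_N=N^{-d}\sum_{\eta\in Q_N}e_\eta$. For all $\zeta\in\Z^d$,
\begin{align}
\Big|N^{-d}\sum_{\eta\in Q_N}\langle\rho,e_{\eta+\zeta}\rangle-\rho(\{0\})\Big|&\leq\int_{x\neq0}|P_N(x)|\,d|\rho|(x),\label{w1}\\
N^{-d}\sum_{\eta\in Q_N}|\langle\rho,e_{\eta+\zeta}\rangle|&\leq\Big(\iint|P_N(x-x')|\,d|\rho|(x)\,d|\rho|(x')\Big)^{1/2}.\label{w2}
\end{align}
As $N\to\infty$, the right side of \eqref{w1} tends to $0$. So does the right side of \eqref{w2} if $\rho$ has no atoms.
\end{lem}

\begin{proof}
The average in \eqref{w1} equals $\langle\rho,e_\zeta P_N\rangle$. For \eqref{w2}, apply the Cauchy--Schwarz inequality and expand the squares. The limits hold because $|P_N|\leq1$ and $P_N(x)\to0$ for $x\neq0$.
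\end{proof}

Applying \eqref{w1} to the translates of $\rho$, we see that a measure $\rho$ on $\T$ has no atoms if $\langle\rho,e_j\rangle\to0$ as $j\to+\infty$.

\smallskip

A \emph{kernel} on $\T^d$ is a family $(\rho_y)_{y\in\Omega}$ of $E$-valued measures on $\T^d$ such that $y\mapsto\langle\rho_y,g\rangle$ is measurable for each continuous $g$, and $\int\|\rho_y\|\,d\mu(y)<\infty$. By the monotone class theorem, $y\mapsto\int h(x,y)\,d\rho_y(x)$ is then measurable for each bounded measurable $h$. The function $(x,y)\mapsto\rho_y(\{x\})$ is measurable, being the limit of the masses of the dyadic cubes that contain $x$. It follows that $(\rho^{\at}_y)$ and $(\rho^c_y)$ are kernels, and that the sums $\sum_xh(x,y)|\rho_y(\{x\})|$ are measurable in $y$.

The next representation is classical (see \cite{Kal}). We include the short proof of the form that we use.

\begin{lem}\label{kernel}
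For each operator $T:L^1(\T^d)\to L^1(\mu;E)$ there is a kernel such that $\int\|\rho_y\|\,d\mu\leq\|T\|$ and $Tg(y)=\langle\rho_y,g\rangle$ almost everywhere, for each trigonometric polynomial $g$.
\end{lem}

\begin{proof}
Fix representatives of the functions $Te_\xi$. Then $u_J(t,y)=T[K_J(t-\cdot)](y)$ is a trigonometric polynomial in $t$, and $\iint|u_J|\,dt\,d\mu\leq\|T\|$. By Fatou's lemma, $\liminf_J\|u_J(\cdot,y)\|_1$ has integral at most $\|T\|$. Moreover $\int u_J(t,y)e_\xi(t)\,dt\to Te_\xi(y)$. Where the lower limit is finite, let $\rho_y$ be the weak$^*$ limit of $u_J(t,y)\,dt$ along a subsequence that realizes it. Elsewhere put $\rho_y=0$. The Fourier coefficients of $\rho_y$ are measurable in $y$, so this is a kernel.
\end{proof}

\subsection{A martingale form of Ornstein's theorem}

From now on $\mathcal D=\Z^m\setminus\{0\}$. Its elements are called \emph{directions}.

\begin{defi}
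A \emph{test martingale} is a finite sequence $F=(v_s,d_s)_{1\leq s\leq r}$ with the following properties. Each $v_s$ is a direction, repetitions being allowed. Each $d_s$ is a real trigonometric polynomial on $\T^r$ that depends only on $\theta_1,\dots,\theta_s$ and has mean zero in $\theta_s$.

If $a=(a_v)_{v\in\mathcal D}$ is a family of vectors in a Euclidean space, we write
$$\|F\|_a=\int_{\T^r}\Big|\sum_{s=1}^ra_{v_s}d_s(\theta)\Big|\,d\theta .$$
For the family $a_v=v^{\otimes k}$, this quantity is denoted by $\|F\|_0$.
\end{defi}

\begin{lem}\label{ornstein}
Let $a=(a_v)$ and $b=(b_v)$ be families in two finite-dimensional Euclidean spaces. Suppose that $\|F\|_b\leq C\|F\|_a$ for all test martingales $F$. Then there is a linear map $\Lambda$ such that $b_v=\Lambda a_v$ for all $v\in\mathcal D$.
\end{lem}

\begin{proof}
By approximation in $L^1(\T^r)$, the assumption remains true when the $d_s$ are bounded measurable functions instead of polynomials. We allow such martingales in this proof. Let $Z$ be the span of the vectors $z_v=(a_v,b_v)$, and let $\varphi(z',z'')=C|z'|-|z''|$. It suffices to show that $\varphi\geq0$ on $Z$, for then $Z$ is the graph of a linear map on the span of the $a_v$.

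\begin{enumerate}
\item {\bf A minorant that is convex along each $z_v$.}

For $z\in Z$, set
$$\Phi(z)=\inf_F\int\varphi\Big(z+\sum_sz_{v_s}d_s(\theta)\Big)\,d\theta .$$
The assumption gives $\Phi(0)=0$. Since $\varphi$ is Lipschitz and positively homogeneous of degree one, $\Phi$ is finite and has the same two properties. Clearly $\Phi\leq\varphi$.

Take $v\in\mathcal D$, $t\in\R$ and two martingales $F_+$, $F_-$. Form a new one as follows. Its first step has direction $v$, and $d_1=\pm t$ on the two halves of $\T$. Then come the steps of $F_+$, written in new variables and multiplied by the indicator of the first half. Last come those of $F_-$, again in new variables, multiplied by the indicator of the second half. Taking infima over $F_\pm$ gives
$$\Phi(z)\leq\tfrac12\Phi(z+tz_v)+\tfrac12\Phi(z-tz_v).$$
Thus $\Phi$ is convex on each line parallel to some $z_v$.

\item {\bf A linear minorant.}

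Choose a basis $z^1,\dots,z^p$ of $Z$ among the $z_v$. Put $\Phi_0=\Phi$ and, for $1\leq j\leq p$,
$$\Phi_j(z)=\lim_{t\to+\infty}\big[\Phi_{j-1}(z+tz^j)-t\,\Phi_{j-1}(z^j)\big].$$
Assume that $\Phi_{j-1}$ is Lipschitz, positively homogeneous and convex along the basis vectors. The bracket is convex in $t$. It is bounded for $t\geq0$, because $t\,\Phi_{j-1}(z^j)=\Phi_{j-1}(tz^j)$. It is therefore nonincreasing, so the limit exists and $\Phi_j\leq\Phi_{j-1}$. The three properties pass to $\Phi_j$, and
$$\Phi_j(z+tz^j)=\Phi_j(z)+t\,\Phi_{j-1}(z^j)\qquad(t\in\R).$$
The identities of this type obtained earlier for $z^1,\dots,z^{j-1}$ pass to the limit as well. Hence $\Phi_p$ is linear and $\Phi_p\leq\varphi$. As $\varphi$ is even, $2\varphi(z)\geq\Phi_p(z)+\Phi_p(-z)=0$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Waves and their means}

Let $X=W^{k,1}(\T^m)$. Our test functions depend on parameters $\eta\in\N^m$ and $\mathbf j=(j_1,\dots,j_r)\in\N^r$. Fix a free ultrafilter on $\N$. For a function $c(\eta,\mathbf j)\geq0$, define
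$$\M c=\lim_N\frac1{N^m}\sum_{\eta\in Q_N}\ \lim_{J_1}\frac1{J_1}\sum_{j_1=1}^{J_1}\cdots\ \lim_{J_r}\frac1{J_r}\sum_{j_r=1}^{J_r}c(\eta,\mathbf j),$$
where all limits are taken in $[0,+\infty]$ along the ultrafilter. The mean $\M$ is monotone, additive and positively homogeneous, and $\M1=1$. In particular $\M(c^{1/2})\leq(\M c)^{1/2}$. For fixed $N$, the finite sum over $\eta$ commutes with the means in $\mathbf j$.

We call $c$ \emph{negligible} if $\M c=0$. A family of vectors is negligible if its norm is. For example, $c$ is negligible if it does not depend on $j_{s+1},\dots,j_r$ and tends to $0$ as $j_s\to\infty$, the other parameters being fixed.

\begin{defi}
Fix directions $v_1,\dots,v_s$ with $s\leq r$, a vector $\eta_0\in\Z^m$, and $q\in\Z^s$ with $q_s\neq0$. The family of functions
$$w=(iq_sj_s)^{-k}e_\xi,\qquad\xi=\eta_0+\eta+q_1j_1v_1+\dots+q_sj_sv_s,$$
indexed by $(\eta,\mathbf j)$, is called a \emph{wave} of direction $v_s$ and frequency $\xi$.
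\end{defi}

Since $\xi/(q_sj_s)\to v_s$ as $j_s\to\infty$,
\begin{equation}\label{wavederiv}
D^kw-v_s^{\otimes k}e_\xi\quad\text{and}\quad D^bw\ \ (b<k)\quad\text{are negligible in }L^1(\T^m).
\end{equation}

Let $F=(v_s,d_s)$ be a test martingale. Write $d_s(\theta)=\sum_qc_s(q)e^{iq\cdot\theta}$, where $q$ runs over a finite subset of $\Z^s$ on which $q_s\neq0$. For $\theta\in\T^r$, we associate with $F$ the trigonometric polynomial
\begin{equation}\label{ftheta}
f_\theta=\sum_{s=1}^r\sum_qc_s(q)\,e^{iq\cdot\theta}\,(iq_sj_s)^{-k}\,e_{\eta+q_1j_1v_1+\dots+q_sj_sv_s}.
\end{equation}
This is a finite combination of waves, and the moduli of the coefficients do not depend on $\theta$. All errors below are therefore bounded by negligible quantities that do not depend on $\theta$.

Put $\Theta(x)=(j_1v_1\cdot x,\dots,j_rv_r\cdot x)\in\T^r$. Then
\begin{equation}\label{shift}
f_\theta(\cdot+z)=e_\eta(z)\,f_{\theta+\Theta(z)}.
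\end{equation}
By \eqref{wavederiv}, $D^kf_\theta(x)$ equals $e_\eta(x)\sum_sv_s^{\otimes k}d_s(\theta+\Theta(x))$ up to a negligible error, and the lower derivatives of $f_\theta$ are negligible. Integrating first in $\theta$, we obtain
\begin{equation}\label{transfer}
\M\int_{\T^r}\|f_\theta\|_X\,d\theta=\|F\|_0.
\end{equation}

\section{The symbol of an operator}

An operator from $X$ to $L^1$ has no kernel in general. It does have one on each arithmetic progression of frequencies, and the atoms of these kernels fit together.

\begin{prop}\label{symbol}
Let $T:X\to L^1(\mu;E)$ be an operator and let $v\in\mathcal D$. There is a purely atomic kernel $(\alpha_{v,y})_{y\in\Omega}$ on $\T^m$ with the following properties.
\begin{enumerate}[(i)]
\item $\int\|\alpha_{v,y}\|\,d\mu(y)\leq2|v|^k\|T\|$.
\item For each wave $w$ of direction $v$ and frequency $\xi$, the function
$y\mapsto Tw(y)-\langle\alpha_{v,y},e_\xi\rangle$
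is negligible in $L^1(\mu;E)$.
\item For almost every $y$, the values of $\alpha_{v,y}$ lie in the span of $\{Te_\xi(y):\xi\in\Z^m\}$. They are real if $T$ maps real functions to real functions.
\end{enumerate}
\end{prop}

We call $\alpha_v(x,y)=\alpha_{v,y}(\{x\})$ the \emph{symbol} of $T$.

\begin{proof}
\begin{enumerate}
\item {\bf Kernels on progressions.}

Let $I:L^1(\T)\to W^{k,1}(\T)$ be the operator given by $I1=0$ and $Ie_j=(ij)^{-k}e_j$ for $j\neq0$. If $p$ is a trigonometric polynomial on $\T^m$, then
$$T_pg=T\big[x\mapsto p(x)\,(Ig)(v\cdot x)\big]$$
defines an operator from $L^1(\T)$ to $L^1(\mu;E)$. Lemma \ref{kernel} gives it a kernel $(\rho_{p,y})$ on $\T$. We choose these kernels for $p=e_\zeta$, denote them by $\rho_{\zeta,y}$, and extend linearly in $p$. Outside one null set,
\begin{equation}\label{progression}
(ij)^{-k}\,Te_{\zeta+jv}(y)=\langle\rho_{\zeta,y},e_j\rangle\quad(\zeta\in\Z^m,\ j\neq0),\qquad\langle\rho_{\zeta,y},1\rangle=0.
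\end{equation}

\item {\bf Estimate of the atomic parts.}

The norm of $T_p$ involves the derivatives of $p$. We claim that the size of the atoms does not:
\begin{equation}\label{atombound}
\int\|\rho^{\at}_{p,y}\|\,d\mu(y)\leq2|v|^k\|T\|\,\|p\|_1.
\end{equation}
Let $G=I(K_{J'}-K_J)$. Then $\|G^{(k)}\|_1\leq2$. For $b<k$, the function $G^{(b)}$ is the convolution of $K_{J'}-K_J$ with a fixed integrable function, so $\|G^{(b)}\|_1\to0$ as $J,J'\to\infty$. By the Leibniz rule and Fubini's theorem,
\begin{align*}
\int\|\rho_{p,y}*(K_{J'}-K_J)\|_1\,d\mu(y)&=\int_\T\big\|T[x\mapsto p(x)G(v\cdot x-t)]\big\|_{L^1(\mu;E)}\,dt\\
&\leq\|T\|\big(2|v|^k\|p\|_1+o(1)\big)
\end{align*}
as $J,J'\to\infty$. When $J'\to\infty$, the measure $\rho_{p,y}*(K_{J'}-K_J)$ tends weak$^*$ to $\rho_{p,y}-\rho_{p,y}*K_J$. The norm of this limit is at least $\|\rho^{\at}_{p,y}\|$, because $\rho_{p,y}*K_J$ has no atoms. Apply Fatou's lemma and then let $J\to\infty$ to get \eqref{atombound}.

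\item {\bf Definition of the symbol.}

By \eqref{atombound}, the map sending $p$ to the function $y\mapsto\rho^{\at}_{p,y}(\T)$ extends to an operator from $L^1(\T^m)$ to $L^1(\mu;E)$. A second use of Lemma \ref{kernel} yields a kernel $(\kappa_y)$ on $\T^m$ such that
$$\langle\kappa_y,e_\zeta\rangle=\rho^{\at}_{\zeta,y}(\T),\qquad\int\|\kappa_y\|\,d\mu\leq2|v|^k\|T\|.$$
We define $\alpha_{v,y}=\kappa_y^{\at}$, so that (i) holds.

A measure takes its values in the span of its Fourier coefficients. Together with \eqref{progression}, this gives the first part of (iii). If $T$ is real, then $\rho_{p,y}$ is real for real $p$, hence so is $\kappa_y$.

\item {\bf Action on waves.}

For $j\geq1$, formula \eqref{progression} gives
$$\langle\rho_{\zeta+v,y},e_j\rangle=(1+1/j)^k\langle\rho_{\zeta,y},e_{j+1}\rangle .$$
The coefficients of the measure $\rho_{\zeta+v,y}-e_1\rho_{\zeta,y}$ thus tend to $0$ as $j\to+\infty$, and this measure has no atoms. By iteration, $\rho^{\at}_{\zeta+jv,y}=e_j\,\rho^{\at}_{\zeta,y}$ for all $j\in\Z$. Taking total masses, we can rewrite \eqref{progression} as
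\begin{equation}\label{threeterms}
(ij)^{-k}\,Te_{\zeta+jv}(y)=\langle\alpha_{v,y},e_{\zeta+jv}\rangle+\langle\kappa^c_y,e_{\zeta+jv}\rangle+\langle\rho^c_{\zeta,y},e_j\rangle .
\end{equation}
Let $w$ be a wave with $v_s=v$. We apply \eqref{threeterms} with $j=q_sj_s$ and $\zeta=\xi-q_sj_sv$. Note that $\zeta$ does not depend on $j_s$.

The image of $\rho^c_{\zeta,y}$ under $t\mapsto q_st$ has no atoms. By \eqref{w2} and dominated convergence, for each fixed $\zeta$,
$$\frac1J\sum_{j_s=1}^J\int|\langle\rho^c_{\zeta,y},e_{q_sj_s}\rangle|\,d\mu(y)\longrightarrow0\qquad(J\to\infty).$$
So the last term of \eqref{threeterms} is negligible.

For the middle term, observe that $\xi-\eta$ does not depend on $\eta$. Hence, for every $\mathbf j$,
$$N^{-m}\sum_{\eta\in Q_N}\int|\langle\kappa^c_y,e_\xi\rangle|\,d\mu\leq\int\sup_{\zeta'\in\Z^m}N^{-m}\sum_{\eta\in Q_N}|\langle\kappa^c_y,e_{\eta+\zeta'}\rangle|\,d\mu .$$
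The right side is independent of $\mathbf j$. It tends to $0$ as $N\to\infty$, again by \eqref{w2} and dominated convergence. This proves (ii).\qedhere
\end{enumerate}
\end{proof}

\begin{rmq}\label{dominated}
For fixed $\zeta$, the functions $(ij)^{-k}Te_{\zeta+jv}$ are dominated by the integrable function $y\mapsto\|\rho_{\zeta,y}\|$, by \eqref{progression}. They tend weakly to $0$ as $|j|\to\infty$, since $e_j$ does so in $L^1(\T)$.
\end{rmq}

\section{The trace of an operator}

Let $S:X\to BV^k(\T^m)$ be an operator, and let $\lambda_S(\xi)=\widehat{Se_\xi}(\xi)$ be its diagonal coefficients. Denote by $\widetilde S$ the Fourier multiplier with these coefficients. For a trigonometric polynomial $f$, the function $\widetilde Sf$ is the average over $z\in\T^m$ of the translates by $-z$ of $S[f(\cdot+z)]$. Therefore
\begin{equation}\label{average}
\|\widetilde Sf\|_X\leq\int_{\T^m}\|S[f(\cdot+z)]\|\,dz .
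\end{equation}
In particular $\widetilde S$ is bounded on $X$, and $|\lambda_S|\leq\|S\|$. For $v\in\mathcal D$ define, with limits along the ultrafilter,
$$\tau_v(S)=\lim_N\frac1{N^m}\sum_{\eta\in Q_N}\ \lim_J\frac1J\sum_{j=1}^J\lambda_S(\eta+jv).$$
This number depends linearly on $S$. It equals $1$ when $S$ is the inclusion.

\begin{prop}\label{trace}
The number $\tau_v(S)$ does not depend on $v$. Its value $\tau(S)$ satisfies
\begin{equation}\label{tracebound}
|\tau(S)|\,\|F\|_0\leq\M\int_{\T^r}\|Sf_\theta\|\,d\theta
\end{equation}
for every test martingale $F$, where $f_\theta$ is given by \eqref{ftheta}.
\end{prop}

\begin{proof}
\begin{enumerate}
\item {\bf Behaviour of the diagonal coefficients.}

Fix $v$, and apply Proposition \ref{symbol} to $T=|v|^{-2k}(v\cdot\nabla)^k\widetilde S$, which maps $X$ to $L^1(\T^m)$. Let $w$ be a wave of direction $v$ and frequency $\xi$. By \eqref{wavederiv}, $Tw-\lambda_S(\xi)e_\xi$ is negligible. Hence so is the function $y\mapsto\lambda_S(\xi)e_\xi(y)-\langle\alpha_{v,y},e_\xi\rangle$. Multiplying by $e_{-\xi}(y)$ and integrating in $y$, we find that
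\begin{equation}\label{diag}
\lambda_S(\xi)-\langle\beta_v,e_\xi\rangle\quad\text{is negligible},
\end{equation}
where $\beta_v$ is the finite measure on $\T^m$ defined by $\langle\beta_v,g\rangle=\iint g(x-y)\,d\alpha_{v,y}(x)\,dy$. The case $\xi=\eta+j_1v$ and \eqref{w1} show that $\tau_v(S)=\beta_v(\{0\})$.

\item {\bf A lower bound.}

Let $b_v=\tau_v(S)\,v^{\otimes k}$. We prove that
\begin{equation}\label{lower}
\|F\|_b\leq\M\int_{\T^r}\|Sf_\theta\|\,d\theta .
\end{equation}
Write $\zeta_q=q_1j_1v_1+\dots+q_sj_sv_s$ for $q\in\Z^s$. By \eqref{wavederiv} and \eqref{diag}, the function $e_{-\eta}D^k\widetilde Sf_\theta$ differs by a negligible error from
$$H_{\eta,\theta}=\sum_s\sum_qc_s(q)\,e^{iq\cdot\theta}\,\langle\beta_{v_s},e_{\eta+\zeta_q}\rangle\,v_s^{\otimes k}\,e_{\zeta_q}.$$
By \eqref{w1}, as $N\to\infty$,
$$N^{-m}\sum_{\eta\in Q_N}H_{\eta,\theta}(x)-\sum_sb_{v_s}d_s(\theta+\Theta(x))\longrightarrow0$$
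uniformly in $x$, $\theta$ and $\mathbf j$. The triangle inequality now gives
$$\|F\|_b\leq\M\int\|H_{\eta,\theta}\|_1\,d\theta=\M\int\|D^k\widetilde Sf_\theta\|_1\,d\theta .$$
Finally, \eqref{average} and \eqref{shift} imply $\int\|\widetilde Sf_\theta\|_X\,d\theta\leq\int\|Sf_\theta\|\,d\theta$. This proves \eqref{lower}.

\item {\bf Independence of the direction.}

From \eqref{lower} and \eqref{transfer} we get $\|F\|_b\leq\|S\|\,\|F\|_0$ for all $F$. Apply Lemma \ref{ornstein}, regarding the complexification of $\Sym^k(\R^m)$ as a real space. After extension of scalars, we obtain a complex linear endomorphism $L$ of this complexification such that
$$Lv^{\otimes k}=\tau_v(S)\,v^{\otimes k}\qquad(v\in\mathcal D).$$
Thus $\Z^m$ is covered by the algebraic sets $\{v:Lv^{\otimes k}=\lambda v^{\otimes k}\}$, where $\lambda$ runs over the finitely many eigenvalues of $L$. A product of nonzero polynomials cannot vanish on $\Z^m$, so one of these sets is the whole space. Hence $\tau_v(S)$ is constant, and \eqref{lower} becomes \eqref{tracebound}.\qedhere
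\end{enumerate}
\end{proof}

\section{Factorizations of the inclusion - Theorem \ref{main2}}

\subsection{Reduction to real operators on the torus}

Let $U\subset\R^m$ be open. Choose a real $\phi\in C_c^\infty(\R^m)$ with $\sum_{z\in2\pi\Z^m}\phi(\cdot+z)^2=1$. After an affine change of variables, we may assume that $U$ contains the support of $\phi$. The operators
$$f\mapsto\phi f,\qquad g\mapsto\sum_{z\in2\pi\Z^m}(\phi g)(\cdot+z)$$
map $BV^k(\T^m)$ to $BV^k(U)$ and back. They preserve $W^{k,1}$, and their composition is the identity of $BV^k(\T^m)$. In Theorem \ref{main2} we may therefore assume that $U=\T^m$. The same operators in dimension $n$ allow us to replace $V=\T^n$ by $V=\R^n$.

If the scalars are complex, we restrict the factorization to real functions and take real parts at the end. The space in the middle, viewed as a real space, is the direct sum of two copies of the corresponding real space.

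So it is enough to treat the following situation. The set $V$ is a disjoint union of one or two open subsets of $\R^n$, the space $Y$ is $W^{l,1}(V)$ or $BV^l(V)$, and
$$A:W^{k,1}(\T^m)\to Y,\qquad B:Y\to BV^k(\T^m)$$
are operators between real spaces whose composition is the inclusion. We extend $A$ and $B$ to complex functions by linearity and keep the same notation.

\smallskip

The space $X$ is separable. Let $\mu_{\mathrm s}$ be a convergent series, with positive coefficients, of the singular parts of the measures $|D^lAf|$, where $f$ runs over a dense sequence in $X$. Put $\mu=dy+\mu_{\mathrm s}$. For all $f\in X$,
$$D^lAf=(\A f)\,\mu ,$$
where $\A$ is an operator from $X$ to $L^1(\mu;E)$ and $E$ is the complexification of $\Sym^l(\R^n)$. When $Y=W^{l,1}(V)$, we simply have $\mu_{\mathrm s}=0$.

For the rest of this section, $\alpha_v(x,y)$ denotes the symbol of $\A$. By Proposition \ref{symbol}(iii), it belongs to $\Sym^l(\R^n)$.

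\begin{lem}\label{loworder}
Let $w$ be a wave and let $\psi\in\R+C_c^\infty(V)$. Then $D^b(\psi Aw)$ is negligible in $L^1(V)$ for $b<l$, and the measure $D^l(\psi Aw)-\psi\,(\A w)\,\mu$ is negligible.
\end{lem}

\begin{proof}
By the Leibniz rule, it suffices to show that $D^bAw$ is negligible for $b<l$. Fix all parameters except $j_s$, and let $j_s\to\infty$. The sequence $D^bAw$ is bounded in $BV^1(V)$, hence relatively compact in $L^1_{\mathrm{loc}}(V)$. By Remark \ref{dominated}, applied to $T=D^bA$, it tends weakly to $0$ and is dominated by an integrable function. It therefore tends to $0$ in $L^1(V)$.
\end{proof}

\subsection{The range of the symbol}

We use two known results.

\begin{enumerate}[(A)]
\item \emph{The rank-one theorem} of Alberti \cite{Alb}, in the form for higher derivatives given in \cite[Theorem 1.3]{DR}. If $g\in BV^l(V)$ is real, then the density $dD^lg/d|D^lg|$ belongs to $\Cone^l(\R^n)$ almost everywhere with respect to the singular part of $|D^lg|$.
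\item \emph{The multiplier theorem} of Mikhlin and H\"ormander \cite{Hor}. A Fourier multiplier on $\R^n$ that is homogeneous of degree zero and smooth off the origin is of weak type $(1,1)$. The constant is controlled by finitely many derivatives of the multiplier on the unit sphere.
\end{enumerate}

\begin{prop}\label{cone}
For $\mu$-almost every $y\in V$, one has $\alpha_v(x,y)\in\Cone^l(\R^n)$ for all $x\in\T^m$ and all $v\in\mathcal D$.
\end{prop}

\begin{proof}
If $l=1$ or $n=1$, the cone is the whole space and there is nothing to prove. In general we may fix $v$, since $\mathcal D$ is countable.

\begin{enumerate}
\item {\bf The singular part of $\mu$.}

Let $\mathcal P$ be the countable set of rational linear combinations of the functions $\cos(\xi\cdot x)$ and $\sin(\xi\cdot x)$. By (A), for $\mu_{\mathrm s}$-almost every $y$, the set $\{\A p(y):p\in\mathcal P\}$ is a rational vector space contained in $\Cone^l(\R^n)$. Its closure is a real subspace $L_y\subset\Cone^l(\R^n)$. By Proposition \ref{symbol}(iii), $\alpha_v(x,y)$ is real and belongs to $L_y+iL_y$. Hence it belongs to $L_y$.

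\item {\bf An elliptic estimate.}

Let $u\in\Sym^l(\R^n)\setminus\Cone^l(\R^n)$, and let $\Pi_u$ be the orthogonal projection onto $u^\perp$. Then $\Pi_u\zeta^{\otimes l}\neq0$ for $\zeta\neq0$. The matrix-valued multiplier
$$z\longmapsto\frac{z\cdot\Pi_u\zeta^{\otimes l}}{|\Pi_u\zeta^{\otimes l}|^2}\ \zeta^{\otimes l}$$
sends $\Pi_uD^lg$ to $D^lg$, and (B) applies to its entries. A weak type $(1,1)$ bound controls the integral of the square root over a set of finite measure. Thus, for every ball $O$ and every $g\in C_c^\infty(\R^n)$,
\begin{equation}\label{elliptic}
\frac1{|O|}\int_O|D^lg|^{1/2}\,dy\leq\Big(\frac{C_u}{|O|}\,\|\Pi_uD^lg\|\Big)^{1/2}.
\end{equation}
The constant $C_u$ is locally bounded on the open set $\Sym^l(\R^n)\setminus\Cone^l(\R^n)$. By mollification and Fatou's lemma, \eqref{elliptic} holds for compactly supported $g\in BV^l(\R^n)$, with the density of the absolutely continuous part of $D^lg$ on the left.

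\item {\bf The absolutely continuous part of $\mu$.}

For $\chi\in\mathcal P$ and $u$ as above, set
$$\gamma(y)=\Big(2\max_x|\chi(x)\alpha_v(x,y)|-\sum_x|\chi(x)\alpha_v(x,y)|\Big)_+,\qquad\Gamma(y)=\sum_x|\chi(x)\,\Pi_u\alpha_v(x,y)|.$$
Both functions are $\mu$-integrable. For every $\xi$,
\begin{equation}\label{twosided}
|\langle\alpha_{v,y},\chi e_\xi\rangle|\geq\gamma(y),\qquad|\Pi_u\langle\alpha_{v,y},\chi e_\xi\rangle|\leq\Gamma(y).
\end{equation}
Take a ball $O$ whose double $2O$ is relatively compact in $V$, and $\psi\in C_c^\infty(2O)$ with $0\leq\psi\leq1$ and $\psi=1$ on $O$. Let $w=(ij_1)^{-k}e_\xi$ with $\xi=\eta+j_1v$. The function $\chi w$ is a finite combination of waves of direction $v$. Therefore $\A(\chi w)(y)-\langle\alpha_{v,y},\chi e_\xi\rangle$ is negligible in $L^1(\mu;E)$.

Apply \eqref{elliptic} to $g=\psi A(\chi w)$ and take the mean $\M$. Using Lemma \ref{loworder}, the bounds \eqref{twosided} and the inequality $\M(c^{1/2})\leq(\M c)^{1/2}$, we obtain
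$$\frac1{|O|}\int_O\gamma^{1/2}\,dy\leq\Big(\frac{C_u}{|O|}\int_{2O}\Gamma\,d\mu\Big)^{1/2}.$$
By Lebesgue's differentiation theorem, $\gamma(y)\leq2^nC_u\Gamma(y)$ for Lebesgue-almost every $y$. One exceptional set serves for all $\chi\in\mathcal P$ and for all $u$ in a countable dense subset of $\Sym^l(\R^n)\setminus\Cone^l(\R^n)$.

Fix $y$ outside this set and fix $x$. Let $\chi$ run through a uniformly bounded sequence in $\mathcal P$ that converges pointwise to the indicator of $\{x\}$. In the limit,
$$|\alpha_v(x,y)|\leq2^nC_u\,|\Pi_u\alpha_v(x,y)|.$$
If $\alpha_v(x,y)$ were outside the cone, we could let $u$ tend to it. The right side would tend to $0$, giving $\alpha_v(x,y)=0$. This is absurd, since $0$ lies in the cone.\qedhere
\end{enumerate}
\end{proof}

\subsection{Localization of the trace}

We normalize the symbol by setting
$$\omega(x,y)=\sum_{v\in\mathcal D}e^{-|v|}|\alpha_v(x,y)|,\qquad a_v(x,y)=\frac{\alpha_v(x,y)}{\omega(x,y)},$$
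with $a_v=0$ where $\omega$ is zero or infinite. Each $a_v$ is bounded. By Proposition \ref{symbol}(i), the formula
$$\int g\,d\nu=\int_V\sum_xg(x,y)\,\omega(x,y)\,d\mu(y)$$
defines a finite Borel measure $\nu$ on $\T^m\times V$. Its second marginal is absolutely continuous with respect to $\mu$.

Let $\mathcal F$ be the countable set of test martingales $F$ with $\|F\|_0\neq0$ whose Fourier coefficients have rational real and imaginary parts. For $F\in\mathcal F$, put
$$h_F(x,y)=\frac{\|F\|_{a(x,y)}}{\|F\|_0},\qquad\text{and let}\qquad h=\inf_{F\in\mathcal F}h_F .$$
These functions are bounded and measurable.

\begin{prop}\label{local}
One has $\displaystyle\|B\|\int h\,d\nu\geq1$.
\end{prop}

\begin{proof}
For $\psi\in\R+C_c^\infty(V)$ and a trigonometric polynomial $\chi$ on $\T^m$, both real, consider the operator
$$S_{\chi,\psi}f=B\big[\psi\,A(\chi f)\big]$$
from $X$ to $BV^k(\T^m)$. Let $t(\chi,\psi)=\tau(S_{\chi,\psi})$. The form $t$ is bilinear, and $t(1,1)=1$ because $BA$ is the inclusion.

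\begin{enumerate}
\item {\bf Estimate by one martingale.}

Let $F\in\mathcal F$. The function $\chi f_\theta$ is a finite combination of waves. By Lemma \ref{loworder},
$$\|S_{\chi,\psi}f_\theta\|\leq\|B\|\int_V|\psi|\,|\A(\chi f_\theta)|\,d\mu$$
up to a negligible error. By Proposition \ref{symbol}(ii), we make another negligible error if we replace $\A(\chi f_\theta)(y)$ by
$$\sum_x\chi(x)\,e_\eta(x)\sum_s\alpha_{v_s}(x,y)\,d_s(\theta+\Theta(x)).$$
Use the triangle inequality in $x$, and then integrate in $\theta$. The shift $\Theta(x)$ disappears, and the integral is at most
$$\sum_x|\chi(x)|\,\omega(x,y)\,\|F\|_{a(x,y)}.$$
Together with Proposition \ref{trace}, this yields
\begin{equation}\label{onemart}
|t(\chi,\psi)|\leq\|B\|\int|\chi(x)\psi(y)|\,h_F(x,y)\,d\nu(x,y).
\end{equation}
The point is that the left side does not depend on $F$.

\item {\bf Extension to Borel functions.}

Using \eqref{onemart} for one fixed $F$, we get
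$$|t(\chi,\psi)-t(\chi',\psi')|\leq C\int\big(|\chi-\chi'|\,|\psi|+|\chi'|\,|\psi-\psi'|\big)\,d\nu .$$
A real bounded Borel function on $\T^m$, or on $V$, is the limit of a uniformly bounded sequence of admissible functions $\chi$, or $\psi$, almost everywhere for the corresponding marginal of $\nu$. Hence $t$ extends to a bilinear form on real bounded Borel functions. By dominated convergence, the extension satisfies \eqref{onemart} for every $F\in\mathcal F$.

\item {\bf Choice of a martingale on each rectangle.}

Let $F_1,\dots,F_p\in\mathcal F$. Take finite Borel partitions of $\T^m$ and of $V$, and let $\mathcal R$ be the product partition. Expand $t(1,1)$ by bilinearity, and on each rectangle use the best of the $p$ estimates \eqref{onemart}. This gives
$$1\leq\|B\|\sum_{R\in\mathcal R}\min_{j\leq p}\int_Rh_{F_j}\,d\nu=\|B\|\int\min_{j\leq p}\mathbb E_\nu\big(h_{F_j}\mid\mathcal R\big)\,d\nu .$$
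Let $\mathcal R$ run through an increasing sequence of product partitions that generates the Borel sets. The conditional expectations converge in $L^1(\nu)$, so $1\leq\|B\|\int\min_{j\leq p}h_{F_j}\,d\nu$. It remains to enumerate $\mathcal F$ and to let $p\to\infty$.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By Proposition \ref{local}, the set $\{h>0\}$ has positive $\nu$-measure. By Proposition \ref{cone}, it contains a point $(x,y)$ at which $a_v(x,y)\in\Cone^l(\R^n)$ for all $v\in\mathcal D$. At this point,
$$\|F\|_0\leq h(x,y)^{-1}\,\|F\|_{a(x,y)}$$
for all $F\in\mathcal F$. The inequality is trivial when $\|F\|_0=0$, and it extends to all test martingales by continuity in the coefficients. Lemma \ref{ornstein} provides a linear map $\Lambda:\Sym^l(\R^n)\to\Sym^k(\R^m)$ with $\Lambda a_v(x,y)=v^{\otimes k}$ for all $v\in\mathcal D$.
\end{proof}

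\section{Proof of Theorem \ref{main1} and of the corollaries}

\begin{proof}[Proof of Corollary \ref{numerical}]
Let $\Lambda$ be given by Theorem \ref{main2}. Its range contains the tensors $v^{\otimes k}$, $v\in\Z^m$, so it is onto. This is the inequality between binomial coefficients.

Let $\varepsilon_1,\dots,\varepsilon_m$ be the standard basis of $\R^m$, and put
$$p_j(\zeta)=\big(\Lambda\zeta^{\otimes l}\big)\cdot\varepsilon_j^{\otimes k}\qquad(1\leq j\leq m).$$
These are homogeneous polynomials of degree $l$ in $n$ variables. Suppose that $m>n$. The dimension of the space of forms of degree $d$ in $m$ variables grows like $d^{m-1}$. For forms of degree $dl$ in $n$ variables, it grows only like $d^{n-1}$. So, for large $d$, there is a nonzero form $R$ of degree $d$ with $R(p_1,\dots,p_m)=0$.

Given $v\in\Z^m$, write $v^{\otimes k}=\Lambda(t\zeta^{\otimes l})$. The coordinates of $v$ satisfy $(v\cdot\varepsilon_j)^k=t\,p_j(\zeta)$ for all $j$. Hence
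$$R\big((v\cdot\varepsilon_1)^k,\dots,(v\cdot\varepsilon_m)^k\big)=0\qquad\text{for all }v\in\Z^m .$$
This forces $R=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
If $W^{k,1}(U)$ is isomorphic to $W^{l,1}(V)$, its identity factors through $W^{l,1}(V)$, and so does its inclusion in $BV^k(U)$. If $BV^k(U)$ is isomorphic to $BV^l(V)$, the same inclusion factors through $BV^l(V)$. In both cases Corollary \ref{numerical} applies, and it also applies with the roles of $(k,U)$ and $(l,V)$ exchanged. Therefore $m=n$ and
$$\binom{n+k-1}{k}=\binom{n+l-1}{l}.$$
For $n\geq2$, the left side is strictly increasing in $k$. Hence $k=l$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{complemented}]
A Banach space is isomorphic to a complemented subspace of $Y$ exactly when its identity factors through $Y$. The condition $m\leq n$ is thus necessary, by Corollary \ref{numerical}. Conversely, let $m<n$ and fix $\phi\in C_c^\infty(\R^{n-m})$ with integral $1$. The operator $f\mapsto f\otimes\phi$ has a left inverse, namely integration in the last $n-m$ variables. Both operators are bounded for $W^{k,1}$ and for $BV^k$.
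\end{proof}

\end{document}
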